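# The variance in Linnik's problem: an unconditional asymptotic for almost all $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shubin proved, assuming GRH, that the number of solutions of $x^2+y^2+z^2=n$ in a small random cap has variance at most a constant times its mean. We prove unconditionally that the variance is asymptotic to the mean, as conjectured by Bourgain, Rudnick and Sarnak, for all $n$ outside a power-saving exceptional set. The result is uniform in the cap, and $n$ need not be squarefree. For almost all $n$ the asymptotic extends to caps of area $(\log n)^{-B}$, which is optimal apart from the value of $B$.

## 1. Introduction

Let $\mathcal A$ be the set of positive integers $n\not\equiv0,4,7\pmod 8$. Put
$$\mathcal E(n)=\{x/\sqrt n:\ x\in\mathbb Z^3,\ |x|^2=n\},\qquad N_n=\#\mathcal E(n).$$
Let $\sigma$ be the invariant probability measure on $S^2$, let $B_R$ be a cap of angular radius $R$, and let
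$$V(n,\Omega)=\int_{SO(3)}\big(\#(\mathcal E(n)\cap g\Omega)-N_n\sigma(\Omega)\big)^2\,dg .$$
Bourgain, Rudnick and Sarnak [BRS, Conjecture 1.6] conjectured that $V(n,\Omega)\sim N_n\sigma(\Omega)$ for caps and annuli with $N_n^{-1+\delta}\le\sigma(\Omega)\le N_n^{-\delta}$.

### Previous results

- Under the Lindelöf hypothesis, $V\ll n^\varepsilon N_n\sigma(\Omega)$ for squarefree $n$ [BRS]. Burrin and Gröbner [BG] extended this, for caps, to all $n\in\mathcal A$. They also proved it unconditionally for the primitive points when $n$ is an odd square.
- Under GRH, Shubin [Sh] proved $V\ll N_n\sigma(B_R)$ for squarefree $n$ and $\sigma(B_R)=N_n^{-\delta}$, with $0<\delta<1$ fixed.
- Unconditionally, Lutsko [Lu] obtained an upper bound of the conjectured order for the average of $V(n,B_R)$ over $n$.
- Humphries and Radziwiłł [HR] obtained the asymptotic for certain very thin annuli, a range that contains no caps. They also showed that it fails for caps of area $(\log n)^{-b}$, $0<b<1/16$, for almost all squarefree $n\equiv3\pmod 8$.

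In [BRS] a sequel was announced that would prove the conjecture for almost all $n$. To my knowledge it has not appeared, and no asymptotic for caps in the conjectured range has been published, even under GRH.

### New results

All the results below are unconditional.

**Theorem 1.** There is an absolute constant $A$ such that, for $\varepsilon>0$, $X\ge3$ and $1/X\le\rho\le1$,
$$\sum_{n\in\mathcal A,\ n\le X}\frac1n\sup_{0<R\le\rho}\Big|\frac{V(n,B_R)}{\sigma(B_R)}-N_n\Big|^2\ll_\varepsilon X\rho^{1/2-\varepsilon}(\log X)^A .$$
Consequently, for $0<\eta\le1$, all but $O_\varepsilon(\eta^{-2}X\rho^{1/2-\varepsilon}(\log X)^{A+2})$ of these $n$ satisfy
$$\Big|\frac{V(n,B_R)}{N_n\sigma(B_R)}-1\Big|\le\eta\tag{1}$$
for every $R\le\rho$ simultaneously.

**Corollary 2.** (a) Fix $0<\delta<1$ and $0<\kappa<\delta/16$. For all $n\in\mathcal A$, with $O(X^{1-\delta/8+2\kappa+\varepsilon})$ exceptions up to $X$, (1) holds with $\eta=n^{-\kappa}$ for every cap with $\sigma(B_R)\le N_n^{-\delta}$.

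(b) There is an absolute constant $B$ such that for all $n\in\mathcal A$, with $O(X/\log^2X)$ exceptions up to $X$, (1) holds with $\eta=1/\log n$ for every cap with $\sigma(B_R)\le(\log n)^{-B}$.

**Theorem 3.** For any annulus $\Omega$ of angular width $w\in[1/X,1]$,
$$\sum_{n\in\mathcal A,\ n\le X}\frac1n\Big|\frac{V(n,\Omega)}{\sigma(\Omega)}-N_n\Big(1+\frac{\sigma(\Omega\cap-\Omega)}{\sigma(\Omega)}\Big)\Big|^2\ll_\varepsilon Xw^{1/2-\varepsilon}(\log X)^A .$$

The extra term comes from the symmetry $\mathcal E(n)=-\mathcal E(n)$. It vanishes unless $\Omega$ meets its own equator.

Compared with [Sh], we remove GRH and the squarefree condition, replace the upper bound by the conjectured asymptotic, and allow much larger caps. Corollary 2 also goes beyond the statement announced in [BRS]. It reaches logarithmic areas, and its exceptional sets are small enough that it applies to almost all primes in $\mathcal A$. By [HR], part (b) is false for $B<1/16$.

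The price is the exceptional set. We do not prove the conjecture for every $n$, and for an arbitrary individual squarefree $n$ Shubin's conditional bound remains the best known. As noted in [HR], the conjecture for every $n$ would imply cases of the Lindelöf hypothesis.

### Method and notation

As in [BRS, HR, Sh], the variance is a first moment of $L(\frac12,f)L(\frac12,f\otimes\chi_D)$ over modular forms $f$. We regard $L(\frac12,f\otimes\chi_D)$ as a matrix indexed by $(D,f)$. We show that its operator norm drops by a power of the weight once a short Dirichlet series is removed.

Heath-Brown's large sieve [HB] alone would lose a factor $X^\varepsilon$, which is too much for Corollary 2(b). We avoid this loss by adapting Li's device of inflating discriminants by prime squares [Li] from one form to the whole family.

The letter $C$ denotes absolute constants and $\varepsilon$ small positive numbers; both may change from line to line. We write $\tau$ for the divisor function, $\langle t\rangle=1+|t|$, and $\sum^\flat$ for a sum over odd squarefree positive integers. Throughout, $X\ge3$ and $K\ge4$, and
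$$a\lessapprox b\quad\text{means}\quad a\ll_\varepsilon K^\varepsilon(\log X)^C\,b .$$

## 2. Preliminaries

### Modular forms

Weights satisfy $k\equiv2\pmod4$ and $k\ge6$. Let $H_k$ be the set of newforms of weight $k$, level $2$ and root number $+1$. Their normalised Hecke eigenvalues are real, with $|\lambda_f(a)|\le\tau(a)$ and $\lambda_f(2^\nu)=2^{-\nu/2}$. Put
$$\omega_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}\langle f,f\rangle},\qquad \mu_f=\omega_fL(\tfrac12,f),\qquad \mathcal F=\bigcup_{K<k\le2K}H_k .$$
Then $\#\mathcal F\ll K^2$. The product $(k-1)\omega_fL(1,\mathrm{sym}^2f)$ is an absolute constant, and $k^{-\varepsilon}\ll L(1,\mathrm{sym}^2f)\ll k^\varepsilon$ [HL].

The letter $D$ denotes a fundamental discriminant, with $D=1$ allowed. The series $L(s,f\otimes\chi_D)=\sum\lambda_f(a)\chi_D(a)a^{-s}$ belongs to a newform whose level and root number are
$$(q_D,\epsilon_D)=\begin{cases}(2D^2,\ \chi_D(-2)),&D\text{ odd},\\ (D^2,\ -\chi_D(-1)),&D\text{ even}.\end{cases}$$
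Neither depends on $f$. Let $\mathcal D$ be the set of discriminants of the fields $\mathbb Q(\sqrt{-n})$, $n\in\mathcal A$. For $D\in\mathcal D$ we have $\epsilon_D=1$.

### Weyl sums

Put $W_\phi(n)=\sum_{x\in\mathcal E(n)}\phi(x)$. Summing over an orthonormal basis of spherical harmonics of degree $m$, define
$$S_m(n)=\sum_\phi|W_\phi(n)|^2=(2m+1)\sum_{x,x'\in\mathcal E(n)}P_m(x\cdot x'),$$
where $P_m$ is the Legendre polynomial. This vanishes for odd $m$.

Let $m\ge2$ be even and $k=2m+2$. The basis can be chosen to contain a Hecke eigenfunction $\phi_f$ for each $f\in H_k$, with all other basis elements having zero Weyl sums. We use two standard formulas for $W=W_{\phi_f}$.

The first is Waldspurger's formula. For squarefree $n\in\mathcal A$, with $D$ the discriminant of $\mathbb Q(\sqrt{-n})$,
$$|W(n)|^2=c_*(2m+1)\sqrt n\,\mu_fL(\tfrac12,f\otimes\chi_D).\tag{2}$$
See [MW, Theorem 4.1], and [BRS], [HR, §2], [Sh, §1] for this case. We only need that $c_*>0$ depends at most on $n\bmod 8$. Its value is found in §5.

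The second is the Eichler–Shimura relation for the associated theta series (see [BSS], [Shi]). For odd primes $p$,
$$W(p^2n)+\Big(\frac{-n}p\Big)W(n)+pW(n/p^2)=\sqrt p\,\lambda_f(p)W(n),$$
where $W(n/p^2)=0$ if $p^2\nmid n$. Write $n\in\mathcal A$ as $n_0g^2$ with $n_0$ squarefree, so that $g$ is odd. Solving the recursion gives
$$W(n)=\sqrt g\,\xi_f\,W(n_0),\qquad \xi_f=\prod_{p^j\|g}\Big(\lambda_f(p^j)-\frac{\chi_D(p)}{\sqrt p}\lambda_f(p^{j-1})\Big).\tag{3}$$

The classical formula for sums of three squares reads
$$N_n=\frac{24}\pi\sqrt n\,L(1,\chi_D)\prod_{p^j\|g}\Big(1+(1-\chi_D(p))\sum_{i=1}^jp^{-i}\Big).\tag{4}$$
In particular $N_n\ll\sqrt n\log^3(2n)$. By Page's theorem and [MV, Theorem 11.4], $L(1,\chi_D)\gg1/\log X$ for all but at most one $D\in\mathcal D$ with $|D|\le4X$. Hence
$$N_n\gg\sqrt n/\log X\quad\text{for all but }O(\sqrt X)\text{ of the }n\in\mathcal A,\ n\le X.\tag{5}$$

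### Mean values

**Lemma 4.** For $N,E,Y\ge1$ and arbitrary complex coefficients:

(a) $\displaystyle\sum_{a\le N}\Big|\sum_{f\in\mathcal F}c_f\lambda_f(a)\Big|^2\ll K^\varepsilon(N+K^2)\|c\|^2$.

(b) $\displaystyle\sum_{|D|\le Y}\Big|\sum\nolimits^\flat_{e\le E}\alpha_e\chi_D(e)\Big|^2\ll E^\varepsilon(Y+E)\|\alpha\|^2$.

(c) $\displaystyle\sum_{f\in\mathcal F}|L(\tfrac12+it,\mathrm{sym}^2f)|^2\ll K^{2+\varepsilon}\langle t\rangle^C$.

*Proof.* (a) The dual form of [DI, Theorem 2] gives this bound with $(KN)^\varepsilon$ in place of $K^\varepsilon$. That suffices for $N\le K^{12}$.

For larger $N$, use that $\sum\lambda_f(a)\lambda_{f'}(a)a^{-s}$ equals $L(s,f\times f')/\zeta(2s)$, up to an Euler factor at $2$ bounded on $\Re s\ge3/4$. It has a pole at $s=1$ only if $f=f'$, with residue $O(K^\varepsilon)$. By convexity it is $O(K\langle t\rangle)$ on $\Re s=3/4$. Thus
$$\sum_a\lambda_f(a)\lambda_{f'}(a)\exp(-a/N)\ll 1_{f=f'}K^\varepsilon N+KN^{3/4}.$$
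Opening the square gives (a), because $K^3N^{3/4}\le N$.

(b) Heath-Brown [HB, Theorem 1] gives this bound with $(YE)^\varepsilon$, which suffices for $Y\le E^3$. Otherwise extend the sum to all integers $|D|\le Y$ and open the square. Each off-diagonal character sum is at most $E^2$, so the total is $O((Y+E^3)\|\alpha\|^2)$.

(c) The function $L(s,\mathrm{sym}^2f)=(1-4^{-s})\zeta(2s)\sum_b\lambda_f(b^2)b^{-s}$ is entire, with analytic conductor $O(K^2\langle t\rangle^3)$. Let $N=K^{1+\varepsilon}\langle t\rangle^2$. The approximate functional equation [IK, Theorem 5.3 and Proposition 5.4] gives
$$L(\tfrac12+it,\mathrm{sym}^2f)\ll1+(K\langle t\rangle)^\varepsilon\int_{\mathbb R}\Big|\sum_{b\le N}\alpha_b(v)\lambda_f(b^2)\Big|\exp(-|v|)\,dv,$$
where $\alpha_b(v)\ll b^{-1/2}$ is independent of $f$. Apply the dual of (a) with length $N^2$. ∎

**Lemma 5.** There is an absolute $c_0\in(0,1)$ such that
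$$\sum_{f\in H_k}\mu_f\lambda_f(\ell)=\ell^{-1/2}+O(2^{-k})\qquad(1\le\ell\le c_0k).$$
Also $\sum_{f\in H_k}\mu_f^2\ll k^{-1+\varepsilon}$.

*Proof.* For $F\in S_k(\Gamma_0(2))$, write its Fourier coefficients as $\lambda_F(a)a^{(k-1)/2}$, and put $F^*(z)=(\sqrt2z)^{-k}F(-1/2z)$. Splitting Hecke's integral at $i/\sqrt2$ gives
$$L(\tfrac12,F)=\sum_a\frac{\lambda_F(a)-\lambda_{F^*}(a)}{\sqrt a}\,Q(\sqrt2\pi a),\qquad Q(x)=\frac{\Gamma(k/2,x)}{\Gamma(k/2)}.\tag{6}$$
Here $Q(x)\le2^{k/2}\exp(-x/2)$ and $0\le1-Q(x)\le x^{k/2}/\Gamma(k/2+1)$.

The functional $F\mapsto L(\frac12,F)$ vanishes on newforms of root number $-1$. It also vanishes on oldforms, since level one forms of weight $k\equiv2\pmod4$ have root number $-1$. Hence, summing over an orthonormal basis of the whole space,
$$\sum_{f\in H_k}\mu_f\lambda_f(\ell)=\frac{\Gamma(k-1)}{(4\pi)^{k-1}}\sum_FL(\tfrac12,F)\overline{\lambda_F(\ell)}.$$
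Insert (6) and apply Petersson's formula at the cusp pairs $(\infty,\infty)$ and $(0,\infty)$ [Iw, Chapter 3]. The diagonal gives $\ell^{-1/2}Q(\sqrt2\pi\ell)$. Bound the Kloosterman sums trivially and use $|J_{k-1}(x)|\le(x/2)^{k-1}/\Gamma(k)$. The remaining terms are
$$\ll\sum_aa^{-1/2}Q(\sqrt2\pi a)\frac{(2\pi\sqrt{a\ell})^{k-1}}{\Gamma(k)}\ll(C\ell/k)^{k/2}.$$
The same bound holds for $1-Q(\sqrt2\pi\ell)$. This proves the first claim.

The strip $0\le\Re z\le1$, $\Im z\ge1/100$ is covered by $O(1)$ fundamental domains. Parseval's identity on this strip gives
$$\frac{\Gamma(k-1)}{(4\pi)^{k-1}}\sum_{a\le k}|\lambda_F(a)|^2\ll\langle F,F\rangle .$$
By duality, $\sum_f\omega_f|\sum_{a\le k}\alpha_a\lambda_f(a)|^2\ll\|\alpha\|^2$. For $f\in H_k$ we have $f^*=-f$, and the terms $a>k$ in (6) contribute $O(1)$. Therefore $\sum_f\omega_fL(\frac12,f)^2\ll\log k$. Finally, $\omega_f\ll k^{-1+\varepsilon}$. ∎

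## 3. A large sieve for twisted $L$-values

For a matrix $T=(T(D,f))$ with $f\in\mathcal F$, put
$$\|T\|_Y^2=\max_{\|c\|=1}\sum_{|D|\le Y}\Big|\sum_fc_fT(D,f)\Big|^2 .$$
Say that a function of $(D,f,f')$ has *mass* at most $\mathfrak m$ if it is a finite sum $\sum_\nu z_\nu u_\nu(D)v_\nu(f)v'_\nu(f')$ with $|u_\nu|,|v_\nu|,|v_\nu'|\le1$ and $\sum|z_\nu|\le\mathfrak m$. Mass is submultiplicative. Multiplying $T$ entrywise by a function of $(D,f)$ of mass $\mathfrak m$ multiplies $\|T\|_Y$ by at most $\mathfrak m$.

Let $\Lambda=\Lambda(X,K)$ be the least number such that
$$\|L(\tfrac12+it,f\otimes\chi_D)\|_Y^2\le\Lambda Y\langle t\rangle^4\qquad(1\le Y\le X,\ t\in\mathbb R).\tag{7}$$
It is finite by the convexity bound. We will bound $\Lambda$ in terms of itself, and no implied constant will depend on $\Lambda$. For $\theta\ge4$ and $E\ge1/2$ put
$$\mathcal B(E)=K^\varepsilon\log^C(\theta E)\Big[(Y+E)\Big(\theta+\frac{K^2}E\Big)+\frac{\Lambda Y\langle t\rangle^4}\theta\Big].$$

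**Lemma 6.** Let $G$ range over a bounded family of smooth real functions supported in $[1/2,2]$. For $q\ge1$ and $b\in\mathbb Z$ put
$$T_{E,q}(b,f)=\sum\nolimits^\flat_{(e,q)=1}\frac{\lambda_f(e)}{e^{1/2+it}}\Big(\frac be\Big)G(e/E).$$
For $1\le Y\le X$, $E\ge1/2$ and $\theta\ge4$, we have $\|T_{E,q}\|_Y^2\ll\tau(q)^C\mathcal B(E)$.

*Proof.* If $E\le K^2$, Lemma 4(b) followed by 4(a) gives the bound $K^\varepsilon(Y+E)(1+K^2/E)$, which suffices. Steps 1 and 2 below hold for all $E$. Step 3 treats $E>K^2$.

*Step 1: Euler products.* Abbreviate $x=p^{-s}$, $x'=p^{-s'}$, $\lambda=\lambda_f(p)$, $\lambda'=\lambda_{f'}(p)$ and $\chi=\chi_D(p)$. For $j\ge1$ define
$$\mathcal Z_j(s,s')=\prod_{p\nmid2qj}\big(1+\chi(\lambda x+\lambda'x')+(\chi^2-1)\lambda\lambda'xx'\big)\prod_{p\mid j,\ p\nmid2q}\big(1+(p-1)\lambda\lambda'xx'\big).$$
Write this as $L(s,f\otimes\chi_D)L(s',f'\otimes\chi_D)\prod_p\mathcal Y_p$. Each $\mathcal Y_p$ is a polynomial of bounded degree in $x,x',\lambda,\lambda',\chi$. If $p\nmid2qj$, its terms of total degree one in $x,x'$ cancel. So on $\Re s=\Re s'=1/2$ it has mass $1+O(1/p)$ for these $p$, and mass $O(1)$ for the others.

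Deleting the factors $\mathcal Y_p$ with $p>2E$ changes no Dirichlet coefficient whose two indices are at most $2E$. The remaining product is a Dirichlet polynomial. On $\Re s=\Re s'=1/2$ it has mass
$$\ll\tau(qj)^C\log^C(2+E).\tag{8}$$
Taking $j=1$ and $x'=0$ gives the generating series of $T_{E,q}(D,f)$. Apply Mellin inversion, move to the critical line, and use (7) and (8). This gives
$$\|T_{E,q}\|_Y^2\ll\tau(q)^C\log^C(2+E)\,\Lambda Y\langle t\rangle^4.\tag{9}$$

*Step 2: Poisson summation.* Let $\|c\|=1$, put $\mathcal T(b)=\sum_fc_fT_{E,q}(b,f)$, and suppose $16E^2/Z\le X$. We claim that
$$\sum_{|b|\le Z}|\mathcal T(b)|^2\ll K^\varepsilon Z(1+K^2/E)+\tau(q)^C\log^C(2+E)\,\Lambda E\langle t\rangle^4.\tag{10}$$
Majorise $1_{[-1,1]}$ by an even Schwartz function $J$ with $\widehat J$ supported in $[-1,1]$. For odd $a$, Poisson summation in the form of [So, §2] or [Li, Lemmas 2.2 and 2.3] states that
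$$\sum_b\Big(\frac ba\Big)J(b/Z)=\frac Za\sum_{\ell\in\mathbb Z}\mathfrak g_\ell(a)\widehat J(\ell Z/a).$$
Here $\mathfrak g_\ell$ is multiplicative and $\mathfrak g_\ell(p)=(\frac\ell p)\sqrt p$. Also $\mathfrak g_\ell(p^2)$ equals $0$, $-p$ or $p(p-1)$ according as $p\nmid\ell$, $p\|\ell$ or $p^2\mid\ell$.

Open the square and take $a=ee'$. The term $\ell=0$ forces $e=e'$, and Lemma 4(a) bounds it by the first term of (10).

The other terms have $0<|\ell|\le4E^2/Z$. Their sum is
$$\frac ZE\sum_{\ell}\sum_{f,f'}c_f\overline{c_{f'}}\sum\nolimits^\flat_{e,e':\,(ee',q)=1}\frac{\lambda_f(e)\lambda_{f'}(e')}{e^{1/2+it}e'^{\,1/2-it}}\,\frac{\mathfrak g_\ell(ee')}{\sqrt{ee'}}\,\Psi_\ell\Big(\frac eE,\frac{e'}E\Big),$$
where
$$\Psi_\ell(y,y')=(yy')^{-1/2}G(y)G(y')\widehat J\big(\ell Z/(E^2yy')\big).$$
The derivatives of $\Psi_\ell$ are bounded uniformly in $\ell$. So its Mellin transform decays rapidly, uniformly in $\ell$.

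Write $4\ell=Dj^2$, which determines $D$ and $j\ge1$. The generating series of the sum over $e,e'$ is then exactly $\mathcal Z_j$. Delete the $\mathcal Y_p$ with $p>2E$, apply Mellin inversion, and move to $\Re s=\Re s'=1/2$. For fixed $j$ we have $|D|\le16E^2/(Zj^2)\le X$. By (8), Cauchy–Schwarz in $D$, and (7), the total is
$$\ll\frac ZE\sum_j\tau(qj)^C\log^C(2+E)\,\Lambda\frac{E^2}{Zj^2}\langle t\rangle^4 .$$
This proves (10).

*Step 3: inflation.* Let $E>K^2$, and put $P=\theta(1+E/Y)$ and $Z=4YP^2$. Then $16E^2/Z\le Y$. For each prime $p\in(P,2P]$,
$$T_{E,q}(D,f)=T_{E,q}(Dp^2,f)+1_{p\nmid q}\frac{\lambda_f(p)\chi_D(p)}{p^{1/2+it}}\,T_{E/p,pq}(D,f).$$
The integers $Dp^2$ with $|D|\le Y$ are distinct and lie in $[-Z,Z]$. Average over the $\gg P/\log P$ primes $p$, using (10) for the first term and (9) for the second. We obtain
$$\|T_{E,q}\|_Y^2\ll\tau(q)^C\log^C(\theta E)\Big[K^\varepsilon YP+\frac{(E+Y)\Lambda\langle t\rangle^4}P\Big]\ll\tau(q)^C\mathcal B(E).\qquad∎$$

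### From squarefree sums to $L$-values

Fix a smooth nonincreasing $U$ equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $G_0(y)=U(y)-U(2y)$. Write each $a\ge1$ uniquely as $2^\nu e(a)b^2$, with $b$ odd and $e(a)$ odd and squarefree. For $E=1,2,4,\dots$ define
$$L_E(s)=\sum_aG_0(e(a)/E)\lambda_f(a)\chi_D(a)a^{-s}.$$
This converges absolutely for $\Re s>1/2$. For any $u>0$ put
$$I_E(t)=\frac1{2\pi i}\int_{(u)}L_E(\tfrac12+it+w)\gamma_t(w)\frac{dw}w,\qquad \gamma_t(w)=\Big(\frac{\sqrt{q_D}}{2\pi}\Big)^w\frac{\Gamma(\frac k2+it+w)}{\Gamma(\frac k2+it)}\exp(w^2).$$
The approximate functional equation is
$$L(\tfrac12+it,f\otimes\chi_D)=\sum_EI_E(t)+\epsilon_D\Big(\frac{q_D}{4\pi^2}\Big)^{-it}\frac{\Gamma(\frac k2-it)}{\Gamma(\frac k2+it)}\sum_EI_E(-t).\tag{11}$$
The factor before the last sum has mass at most $1$. The weight $\gamma_t(w)$ is also a function of $D$ times a function of $f$. By Stirling's formula,
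$$\gamma_t(w)\ll\big(|D|(K+|t|)\big)^{\Re w}\exp(-|\Im w|)\qquad(-\tfrac12\le\Re w\le2).\tag{12}$$

**Proposition 7.** We have $\Lambda\lessapprox K^2$ and
$$\Big\|\sum_{E\ge\sqrt K}I_E(0)\Big\|_X^2\lessapprox XK^{3/2}+K^2 .$$

*Proof.* Let $s=\frac12+u+it$ with $0<u\le2$. Put $d=(e(a),b)$ and $r=2^\nu db^2$. Then $a/r$ is odd, squarefree and coprime to $b$. With $G(y)=y^{-u}G_0(y)$, this gives
$$L_E(s)=\sum_{\nu\ge0}\ \sum_{b\text{ odd}}\ \sum\nolimits^\flat_{d\mid b}\frac{\lambda_f(r)\chi_D(r)}{r^s}\Big(\frac Ed\Big)^{-u}T_{E/d,b}(D,f).$$
Terms with $E/d<1/2$ vanish, and otherwise $\mathcal B(E/d)\le d\,\mathcal B(E)$. By Lemma 6,
$$\|L_E(s)\|_Y\ll E^{-u}\mathcal B(E)^{1/2}\sum_b\frac{\tau(b)^C}{b^{1+2u}}\ll u^{-C}E^{-u}\mathcal B(E)^{1/2}.$$
Put $E_1=YK\langle t\rangle$. By (12),
$$\|I_E(t)\|_Y\ll u^{-C}(E_1/E)^u\mathcal B(E)^{1/2}.$$
Take $u=1/\log E_1$ for $E\le E_1$, and $u=2$ for $E>E_1$. For any $E_0\ge1$ and $\theta\ge4$ we get
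$$\Big(\sum_{E\ge E_0}\|I_E(t)\|_Y\Big)^2\ll K^\varepsilon\log^C(\theta E_1)\Big[\theta E_1+\frac{YK^2}{E_0}+K^2+\frac{\Lambda Y\langle t\rangle^4}\theta\Big].\tag{13}$$

Take $E_0=1$ and $\theta=\theta_0\langle t\rangle$, and insert (13) into (11). By the minimality of $\Lambda$,
$$\Lambda\ll_\varepsilon K^\varepsilon\log^C(\theta_0XK)\,\big[\theta_0K+K^2+\Lambda/\theta_0\big]\qquad(\theta_0\ge4).$$
Choose $\theta_0$ to be a sufficiently large constant times $K^{2\varepsilon}\log^{2C}(XK)$. The coefficient of $\Lambda$ on the right, including the implied constant, is then at most $1/2$. Hence $\Lambda\lessapprox K^2$.

Now apply (13) again with $t=0$, $Y=X$, $E_0=\sqrt K$ and $\theta=4\sqrt K$. ∎

## 4. The first moment for almost all discriminants

For odd $h$ and $D\in\mathcal D$ put
$$\mathcal M_k(D,h)=\sum_{f\in H_k}\mu_f\lambda_f(h)L(\tfrac12,f\otimes\chi_D),\qquad \varrho_D(h)=\frac1{\sqrt h}\sum_{d\mid h}\chi_D(d).$$

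**Proposition 8.** For arbitrary complex numbers $\beta_k$,
$$\sum_{D\in\mathcal D,\ |D|\le X}\Big|\sum_{K<k\le2K}\beta_k\big(\mathcal M_k(D,h)-2L(1,\chi_D)\varrho_D(h)\big)\Big|^2\lessapprox\tau(h)^2\big(X\sqrt{hK}+K\sqrt X\big)\|\beta\|^2 .$$

*Proof.* Put $c_f=\beta_k\mu_f\lambda_f(h)$ for $f\in H_k$. By Lemma 5,
$$\|c\|^2\ll\tau(h)^2K^{-1+\varepsilon}\|\beta\|^2 .$$
By (11), $\sum_k\beta_k\mathcal M_k=2\sum_fc_f\sum_EI_E(0)$. We may therefore discard from $\sum_EI_E(0)$ any matrix $T$ with
$$\|T\|_X^2\lessapprox XK^{3/2}\sqrt h+K^2.\tag{14}$$

*Step 1: large squarefree part.* Let $E_0$ be the power of $2$ in $[\sqrt K,2\sqrt K)$. Proposition 7 lets us discard all $E>E_0$. With $u=1/\log(XK)$, what remains is
$$\frac1{2\pi i}\int_{(u)}\Phi(\tfrac12+w)\gamma_0(w)\frac{dw}w,\qquad \Phi(s)=\sum_aU\Big(\frac{e(a)}{E_0}\Big)\frac{\lambda_f(a)\chi_D(a)}{a^s}.\tag{15}$$
On this line $\gamma_0(w)$ has mass $O(\exp(-|\Im w|))$ for $|D|\le X$.

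*Step 2: large square part.* Let $Z_p(s)$ be the Euler factor at $p$ of $L(2s,\mathrm{sym}^2f)/\zeta(4s)$. For odd $p$, the Hecke relations give
$$\sum_{j\ge0}\frac{\lambda_f(p^{2j})}{p^{2js}}=Z_p(s),\qquad \sum_{j\ge0}\frac{\lambda_f(p^{2j+1})}{p^{2js}}=\frac{\lambda_f(p)Z_p(s)}{1+p^{-2s}}.$$
Consequently
$$\Phi(s)=\frac{L(2s,\mathrm{sym}^2f)}{\zeta(4s)}\cdot\frac{\prod_{p\mid2D}Z_p(s)^{-1}}{1-\lambda_f(2)\chi_D(2)2^{-s}}\sum\nolimits^\flat_e\frac{U(e/E_0)\lambda_f(e)\chi_D(e)}{e^s\prod_{p\mid e}(1+p^{-2s})}.$$
This is holomorphic, with polynomial growth, on $\Re s\ge1/4$. Estimating the sum over $e$ trivially,
$$\Phi(\tfrac14+it)\ll\tau(|D|)K^{3/8+\varepsilon}\langle t\rangle\,|L(\tfrac12+2it,\mathrm{sym}^2f)|.$$

Put $\psi(a)=U(e(a)/E_0)U(a/K^3)$ and $\Phi^*(s)=\sum_a\psi(a)\lambda_f(a)\chi_D(a)a^{-s}$. The Mellin transform $\widetilde U(z)$ decays rapidly in vertical strips. Its only pole is at $0$, with residue $1$. Hence, for $\Re s=\frac12+u$,
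$$\Phi^*(s)-\Phi(s)=\frac1{2\pi i}\int_{\Re(s+z)=1/4}\Phi(s+z)K^{3z}\widetilde U(z)\,dz .$$
Here $|K^{3z}|\le K^{-3/4}$. By Lemma 4(c),
$$\sum_{|D|\le X}\sum_{f\in\mathcal F}|\Phi^*(s)-\Phi(s)|^2\lessapprox XK^{5/4}\langle\Im s\rangle^C.$$
The left side dominates the squared operator norm. By (14) we may replace $\Phi$ by $\Phi^*$ in (15).

*Step 3: the middle range.* Put $y=c_0K/h$. Consider the terms of $\Phi^*$ with $a>y$ and $M\le a<2M$, where $M\ge1$ is a power of $2$ and $y/2<M\le2K^3$. For a unit vector $(v_f)$ put
$$\alpha(a)=\psi(a)a^{-1/2-w}\sum_fv_f\lambda_f(a)$$
on this range. By Lemma 4(a), $\|\alpha\|^2\ll K^\varepsilon(1+K^2/M)$.

Write $a=e(a)r$. Then $r$ is a square or twice a square, so it takes $O(\sqrt M)$ values. For each $r$ we have $e(a)\le E_r:=\min(2M/r,2E_0)$, and
$$\sum_rE_r\ll\min(M,\sqrt{MK})\ll\min(M,K^2).$$
Apply Lemma 4(b) for each $r$, then the triangle inequality and Cauchy–Schwarz over $r$:
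$$\sum_{|D|\le X}\Big|\sum_a\alpha(a)\chi_D(a)\Big|^2\ll K^\varepsilon\|\alpha\|^2\sum_r(X+E_r)\ll K^\varepsilon\Big(X\sqrt M+\frac{XK^2}{\sqrt M}+K^2\Big).$$
This satisfies (14), and there are $O(\log K)$ values of $M$. So we may discard all $a>y$.

*Step 4: the main term.* Moving the contour to $\Re w=-1/2$ and using (12) gives
$$\frac1{2\pi i}\int_{(u)}a^{-w}\gamma_0(w)\frac{dw}w=1+O\Big(\sqrt{\frac a{|D|K}}\Big).$$
For $a\le y$, the Hecke relations and Lemma 5 give
$$\sum_{f\in H_k}\mu_f\lambda_f(h)\lambda_f(a)=\sum_{d\mid(a,h)}\frac d{\sqrt{ah}}+O(\tau(h)2^{-K}).$$
So the terms $a\le y$ contribute to $\mathcal M_k(D,h)$ the quantity
$$\frac2{\sqrt h}\sum_{d\mid h}\chi_D(d)\sum_{a\le y/d}\psi(da)\frac{\chi_D(a)}a+O\big(\tau(h)(|D|^{-1/2}+K^{-1})\big).$$
The error term is acceptable, since $(\sum|\beta_k|)^2\le K\|\beta\|^2$.

Put $z=c_0\sqrt K/h$. If $1\le a\le z$ and $d\mid h$, then $da\le\sqrt K\le y$ and $\psi(da)=1$. The tail $a>XK$ of the series for $L(1,\chi_D)$ is $O(1/K)$. So the inner sum equals
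$$L(1,\chi_D)+\sum_{z<a\le XK}\frac{\alpha_a\chi_D(a)}a+O(1/K),$$
with $|\alpha_a|\le1$ independent of $D$. Write $a=e(a)r$ again. By Lemma 4(b), the terms $M\le a<2M$ have $\ell^2$-norm over $D$ at most
$$\ll\frac{M^\varepsilon}M\sum_r(X+M/r)^{1/2}(M/r)^{1/2}\ll M^\varepsilon\big(\sqrt{X/M}+1\big).$$
The whole sum over $z<a\le XK$ therefore has squared norm $\lessapprox X/z+\sqrt X$. Multiplying by $\tau(h)^2h^{-1}K\|\beta\|^2$ gives an acceptable bound. ∎

## 5. Proofs of the theorems

Put
$$\mathcal W_y(n)=\sum_{1\le m\le y}\big(S_m(n)-(2m+1)N_n\big).$$
The Christoffel–Darboux formula gives
$$\sum_{m=0}^y(2m+1)P_m(t)=(y+1)\frac{P_y(t)-P_{y+1}(t)}{1-t}.$$
Distinct points of $\mathcal E(n)$ satisfy $1-x\cdot x'\ge1/n$. Separating the pairs $x=x'$ gives the crude bound
$$\mathcal W_y(n)\ll nN_n^2y\ll n^3y.\tag{16}$$

**The constant in (2) is $24/\pi$.** Fix an admissible class modulo $8$. Take $K=X^4$, $h=1$ and $\beta_k=k-1$. For squarefree $n\le X$ in this class, (2), (4) and (16) give
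$$\frac{\sum_k\beta_k\mathcal M_k(D,1)}{\sum_k\beta_k}=\frac{24}{\pi c_*}\,2L(1,\chi_D)+O(1/X).$$
The factor $2$ arises because the weights $k$ correspond only to even $m$. Proposition 8 now gives
$$\Big|\frac{24}{\pi c_*}-1\Big|^2\sum_nL(1,\chi_D)^2\ll X^{1/2+\varepsilon}.$$
The sum over $n$ is $\gg X/\log^2X$ by (5). Letting $X\to\infty$ gives $c_*=24/\pi$.

For even $m\ge2$ define
$$\Delta_m(n)=\frac1{\sqrt n}\Big(\frac{S_m(n)}{2m+1}-2N_n\Big).$$
From now on $K$ is a power of $2$, and $\|\cdot\|_2$ is the $\ell^2$-norm over $n\in\mathcal A$, $n\le X$.

**Proposition 9.** For complex $\beta_m$ supported on even $m$ with $2\le m<K$,
$$\Big\|\sum_m\beta_m\Delta_m\Big\|_2^2\lessapprox\big(X\sqrt K+K\sqrt X\big)\|\beta\|^2 .$$

*Proof.* By a dyadic decomposition we may assume $K/2\le m<K$, so that $K<k=2m+2\le2K$. Write $n=n_0g^2$ and $v=\chi_D(p)/\sqrt p$. The Hecke relations give
$$\big(\lambda_f(p^j)-v\lambda_f(p^{j-1})\big)^2=1+\sum_{i=1}^j\big(\lambda_f(p^{2i})-2v\lambda_f(p^{2i-1})+v^2\lambda_f(p^{2i-2})\big).$$
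Thus in (3) we have $\xi_f^2=\sum_{h\mid g^2}\nu_{D,g}(h)\lambda_f(h)$, where $|\nu_{D,g}(h)|\le\tau(g)$.

Since $\varrho_D(p^l)-v\varrho_D(p^{l-1})=p^{-l/2}$, replacing $\lambda_f$ by $\varrho_D$ on the right of the last display gives
$$1+(1-\chi_D(p))\sum_{i=1}^jp^{-i}.$$
This is exactly the local factor in (4). By (2), (3) and (4),
$$\Delta_m(n)=\frac{24}\pi\sum_{h\mid g^2}\nu_{D,g}(h)\big(\mathcal M_k(D,h)-2L(1,\chi_D)\varrho_D(h)\big).$$
For fixed $g$, apply Proposition 8 with $|D|\le4X/g^2$ and $\sqrt h\le g$. These $n$ contribute
$$\lessapprox\frac{\tau(g)^C}g\big(X\sqrt K+K\sqrt X\big)\|\beta\|^2 .$$
Summing over $g\le\sqrt X$ costs a power of $\log X$. ∎

### Proof of Theorem 1

Put $\mathcal R_K(n)=n^{-1/2}K^{-2}\max_{y<K}|\mathcal W_y(n)|$. We have
$$\mathcal W_y(n)=\sqrt n\sum_{2\le m\le y,\ m\text{ even}}(2m+1)\Delta_m(n)+O(yN_n).$$
We use the Rademacher–Menshov argument. Each initial segment of $[0,K)$ is a union of $O(\log K)$ dyadic intervals, and each $m$ lies in $O(\log K)$ dyadic subintervals of $[0,K)$. Apply Cauchy–Schwarz, and then Proposition 9 on each dyadic interval. This gives the first of the bounds
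$$\|\mathcal R_K\|_2^2\lessapprox XK^{-1/2}+\sqrt X,\qquad \|\mathcal R_K\|_2\ll X^3/K.\tag{17}$$
The second follows from (16).

Let $h_R(m)=\frac12\int_{\cos R}^1P_m(t)\,dt$ and $\sigma_R=\sigma(B_R)\asymp R^2$. By the Funk–Hecke formula and Parseval's identity,
$$V(n,B_R)=\sum_{m\ge1}h_R(m)^2S_m(n),\qquad \sum_{m\ge1}(2m+1)h_R(m)^2=\sigma_R(1-\sigma_R).$$
Let $p_j^{\alpha,\beta}$ be the Jacobi polynomial normalised to equal $1$ at $1$. Legendre's equation and [Sz, (4.5.4)] give
$$h_R(m)=\frac{\sin^2R}4\,p^{1,1}_{m-1}(\cos R),\qquad p_j^{1,1}(t)-p_{j+1}^{1,1}(t)=\frac{j+2}2(1-t)\,p_j^{2,1}(t).$$
By [Sz, Theorem 7.32.2], $p_j^{\alpha,\beta}(\cos R)\ll(1+jR)^{-\alpha-1/2}$ for $R\le\pi/2$. Therefore
$$h_R(m)\ll\frac{R^2}{(1+mR)^{3/2}},\qquad h_R(m)^2-h_R(m+1)^2\ll\frac{mR^6}{(1+mR)^4}.\tag{18}$$
Partial summation gives
$$V(n,B_R)-N_n\sigma_R(1-\sigma_R)=\sum_{m\ge1}\big(h_R(m)^2-h_R(m+1)^2\big)\mathcal W_m(n),$$
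where the boundary term vanishes by (16) and (18). Hence
$$\frac1{\sqrt n}\sup_{R\le\rho}\Big|\frac{V(n,B_R)}{\sigma_R}-N_n\Big|\ll\frac{\rho^2N_n}{\sqrt n}+\sum_K\min(1,K\rho)^4\,\mathcal R_K(n).$$
Use the first bound in (17) for $K\le X^3$ and the second for $K>X^3$. The $\ell^2$-norm of the right side is
$$\ll\big(X^{1/2}\rho^{1/4-\varepsilon}+X^{1/4+\varepsilon}\big)(\log X)^C.$$
Since $\rho\ge1/X$, the first term dominates. This proves the mean-square bound. The bound for the exceptional set follows from Chebyshev's inequality and (5). ∎

### Proof of Corollary 2

Apply Theorem 1 to $X/2<n\le X$ for large $X$, and sum over dyadic $X$.

For (a), discard the exceptions to (5). Then take $\eta=X^{-\kappa}$ and $\rho=X^{-\delta/4}\log X$.

For (b), take $\eta=1/\log X$, $\rho\asymp(\log X)^{-B/2}$, $\varepsilon=1/4$ and $B=8(A+6)$. ∎

### Proof of Theorem 3

Let $\Omega$ have radii $r$ and $r+w$. Put $s=\max_{[r,r+w]}\sin$, so that $\sigma(\Omega)\asymp sw$. Put
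$$h(m)=h_{r+w}(m)-h_r(m),\qquad b_m=(2m+1)h(m)^2/\sigma(\Omega).$$
Bernstein's inequality $P_m(\cos\vartheta)\ll(m\sin\vartheta)^{-1/2}$ gives $h(m)\ll w\sqrt{s/m}$. From (18) and $|h_{\pi-R}(m)|=|h_R(m)|$ we also get $h(m)\ll\sqrt s\,m^{-3/2}$. Thus
$$b_m\ll w\min(1,(mw)^{-2}).$$
Parseval's identity for the even part of $1_\Omega$ gives
$$2\sum_{m\ge2\text{ even}}b_m=1+\frac{\sigma(\Omega\cap-\Omega)}{\sigma(\Omega)}-2\sigma(\Omega),$$
while
$$\frac{V(n,\Omega)}{\sigma(\Omega)}=\sum_{m\ge2\text{ even}}b_m\big(2N_n+\sqrt n\,\Delta_m(n)\big).$$
The term $2\sigma(\Omega)N_n\ll wN_n$ is acceptable. By Proposition 9,
$$\Big\|\sum_{K/2\le m<K,\ m\text{ even}}b_m\Delta_m\Big\|_2^2\lessapprox\big(XK^{-1/2}+\sqrt X\big)\min\big((Kw)^2,(Kw)^{-2}\big).$$
The sum of the square roots over dyadic $K$ is dominated by $K\asymp1/w$. Since $w\ge1/X$, the theorem follows. ∎
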